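\documentclass[reqno]{amsart}
\usepackage{amssymb}
\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Du}{\mathcal D}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Partial regularity for supercritical NLS]{Partial regularity for the defocusing energy-supercritical NLS in three and four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of the Caffarelli--Kohn--Nirenberg theorem for the defocusing nonlinear Schr\"odinger equation, for explicit intervals of energy-supercritical powers in dimensions three and four. No smallness or symmetry is assumed. The global weak solutions obtained by truncating the nonlinearity have locally finite scattering norm outside a compact spacetime set of measure zero. At every time, the Hausdorff dimension of this set is bounded by an explicit number that tends to zero as the power decreases to the energy-critical one.
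\end{abstract}

\maketitle

\section{Introduction}

Our subject is the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+\Delta u=|u|^pu,\qquad u(0)=u_0\in H^3_x(\R^d),
\end{equation}
in the cases
\begin{equation}\label{range}
d=3,\quad 4<p\le5\qquad\text{and}\qquad d=4,\quad 2<p<\tfrac{20}9.
\end{equation}
The rescaling $u\mapsto\lambda^{2/p}u(\lambda^2t,\lambda x)$ preserves the $\dot H^{s_c}_x$ norm, where $s_c=\frac d2-\frac2p$. It also preserves the $L^{dp/2}_x$ norm and the \emph{scattering norm} $L^{(d+2)p/2}_{t,x}$. In the range \eqref{range} we have $s_c>1$. The problem is thus \emph{energy-supercritical}: mass and energy control none of these norms.

Classical solutions exist for a short time, and they can be continued by compactness. For $n\ge1$, put $V_n(s):=s\min\{s,n\}^{p-1}$. The equation
\begin{equation}\label{approx}
iu^n_t+\Delta u^n=V_n(|u^n|)u^n,\qquad u^n(0)=u_0,
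\end{equation}
is energy-subcritical. It has a unique global solution in $C_tH^2_x\cap C^1_tL^2_x$, which conserves mass and energy; see \cite[Chapters 4--6]{Caz}. Hence
\begin{equation}\label{energy}
\sup_{n,t}\int_{\R^d}e_n\,dx<\infty,\qquad e_n:=|u^n|^2+|\nabla u^n|^2+V_n(|u^n|)|u^n|^2 .
\end{equation}

\begin{definition}[Weak solution]\label{D:weak}
We call $u$ a \emph{weak solution} of \eqref{nls} with \emph{energy measure} $\mu$ if, along a subsequence, $u^n\to u$ in $C_tL^2_x$ on compact subsets of $\R\times\R^d$ and $e_n\,dx\,dt\rightharpoonup\mu$.
\end{definition}

Such limits exist by \eqref{energy} and the Arzel\`a--Ascoli theorem, and they solve \eqref{nls} in the sense of distributions; compare \cite{GV}. Each agrees with the classical solution on its lifespan, because $u^n$ does so until its amplitude reaches $n$.

Let $q_*:=\frac{6p-8}{p-4}$ if $d=3$ and $q_*:=8$ if $d=4$. Throughout, we fix any $q$ with $\frac{(d+2)p}2\le q<q_*$.

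\begin{definition}[Singular set]
A point of $\R\times\R^d$ is \emph{regular} if $u\in L^\infty_tL^q_x$ on some neighborhood of it. The remaining points form the \emph{singular set} $\Sigma$. We write $\Sigma_t:=\{x:(t,x)\in\Sigma\}$.
\end{definition}

Near a regular point, $u$ obeys a subcritical bound and its scattering norm is finite. The set $\Sigma$ detects the breakdown of classical solutions; see Remark~\ref{R:blowup}. Define
\[
D:=\frac{(p-4)(13p-3)}{52p-9p^2-12}\quad\text{if }d=3,\qquad D:=\frac{6(p-2)}{7-3p}\quad\text{if }d=4.
\]
Then $D<d$ throughout \eqref{range}, and $D\to0$ as $p\downarrow\frac4{d-2}$.

\begin{theorem}[Partial regularity]\label{T:main}
Assume \eqref{range} and let $u$ be a weak solution of \eqref{nls}. Then $\Sigma$ is a compact subset of $\R\times\R^d$ of Lebesgue measure zero, and
\[
\dim_{\mathcal H}\Sigma_t\le D\qquad\text{for every }t\in\R.
\]
\end{theorem}

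In particular, this bounds the dimension of the blowup set of any classical solution. The dimension bound follows from a local criterion.

\begin{theorem}[Local regularity criterion]\label{T:local}
Assume \eqref{range} and let $u$ be a weak solution with energy measure $\mu$. Let $\gamma>\alpha>D$. The point $(t_0,x_0)$ is regular if
\[
\limsup_{r\to0}\,r^{-2-\alpha-\gamma}\,\mu\bigl(\{|t-t_0|\le r^{2+\alpha},\ |x-x_0|\le r\}\bigr)<\infty .
\]
\end{theorem}

In other words, it suffices that a short time average of the energy in $B(x_0,r)$ be $O(r^\gamma)$.

At the energy-critical power there are no singularities. This is due to Bourgain \cite{B} for radial data, and in general to Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT} for $d=3$ and Ryckman--Visan \cite{RV} for $d=4$. Our starting point is Visan's second proof \cite{V} of the four-dimensional theorem. It couples a frequency-localized Morawetz inequality to an induction on frequency modeled on that of Dodson \cite{Dod}.

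Above the critical power, Killip and Visan \cite{KV} showed in high dimensions that an a priori $\dot H^{s_c}_x$ bound implies scattering. Majdoub and Masmoudi \cite{MM} proved weak--strong uniqueness. Global regularity, however, is false. Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} constructed blowup for certain powers in dimensions $d\ge5$, and Buck--Carballeira--G\'omez-Serrano--Shi \cite{BCGS} did so for $(d,p)=(3,26)$ and $(4,8)$. One is therefore led to ask how large the singular set of a supercritical solution can be. For the Navier--Stokes equations, this question was addressed by Scheffer \cite{Sch} and Caffarelli--Kohn--Nirenberg \cite{CKN}. Their arguments rest on dissipation, which \eqref{nls} lacks. We know of no earlier local regularity criterion for the energy-supercritical NLS without symmetry.

Our results have some limitations. We do not prove that $u$ is bounded near regular points, and we do not claim that $D$ is optimal. The powers treated in \cite{BCGS} lie above \eqref{range}, and we do not decide whether $\Sigma$ can be nonempty in our range.

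\subsection{Outline of the proof}
There are two threats to a local theory. Rough waves emitted by a distant singularity may focus in a quiet region. Also, a nonlinear structure of very high frequency may travel into that region at great speed.

We handle both by an induction on the frequency $L$, over a decreasing family of cylinders whose intersection has nonempty interior. As in De Giorgi's method, the hypothesis concerns the part of the solution above an amplitude $A_L$. It says that this part has little mass, and that its nonlinearity is small in $L^1_{t,x}$.

The inductive step, in Section~\ref{S:ind}, has three parts. First, the dispersive estimate shows that the frequencies below $L$ produced by distant, earlier, or low-amplitude sources have amplitude much less than $A_L$. Second, local conservation of mass shows that the rest of the solution is $O(L^{-1})$ in $L^2_x$. Third, a Morawetz inequality for this remainder improves the $L^1_{t,x}$ bound by a power of $L$.

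The Morawetz inequality is proved in Section~\ref{S:mor}. When $d=4$, the interaction Morawetz method of \cite{CKSTT0,RV} suffices. When $d=3$, we also use a weight solving a Monge--Amp\`ere equation in spacetime. This is an adaptation of Serre's compensated integrability \cite{Serre}. The Schr\"odinger stress tensor is not positive, as Serre's theorem requires. The offending term turns out to have a favorable sign, by a computation of the kind used by Kolesnikov \cite{Kol} for optimal transport maps. In Section~\ref{S:end} we start the induction and prove both theorems.

\section{Notation and useful lemmas}

Implicit constants may depend on $d$, $p$, $u_0$ and the parameters $\kappa,\eps$ of Section~\ref{S:ind}. They never depend on $n$ or, unless indicated, on dyadic parameters. Repeated indices are summed. We write $P_{\le N}$, $P_N$, $P_{>N}$ for the usual Littlewood--Paley operators; the symbol of $P_{\le N}$ equals one on $\{|\xi|\le N\}$ and is supported in $\{|\xi|\le2N\}$. We set
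\[
\beta:=s_c-1>0,\qquad \Du h(t):=-i\int_0^te^{i(t-s)\Delta}h(s)\,ds.
\]

Until the end of Section~\ref{S:ind}, we fix $n$ and write $u$ and $V$ for $u^n$ and $V_n$. Note that $V(s)\le s^p$ and $V(s)\le sV'(s)\le pV(s)$. For $A\ge1$, we split the nonlinearity $F:=V(|u|)u$ as $F=F_A+F^A$, where
\[
F_A:=V(\min\{|u|,A\})u,\qquad F^A:=\bigl(V(|u|)-V(A)\bigr)_+u.
\]
We have $|\nabla F_A|\lesssim V(\min\{|u|,A\})|\nabla u|$ and $V(\min\{|u|,A\})^2\le A^{p-2}V(|u|)|u|^2$. Thus \eqref{energy} gives, at all times,
\begin{equation}\label{F}
\|F\|_{1}\lesssim1,\quad \|F^A\|_{1}\lesssim A^{-1},\quad\|\nabla F_A\|_{2}\lesssim A^p,\quad\|\nabla F_A\|_{1}\lesssim A^{\frac p2-1}.
\end{equation}

\begin{lemma}[Linear estimates]\label{L:lin}
Let $P$ be $P_N$ or $P_{\le N}$. Then
\begin{gather}
\|e^{it\Delta}Pf\|_\infty\lesssim\min\bigl\{N^{\frac d2}\|Pf\|_2,\ |t|^{-\frac d2}\|Pf\|_1\bigr\},\label{disp}\\
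\|P\Du h\|_{L^\infty_{t,x}}\lesssim N^{\frac d2-1}\|Ph\|_{L^\infty_tL^2_x}^{1-\frac2d}\|Ph\|_{L^\infty_tL^1_x}^{\frac2d}\lesssim N^{d-2}\|h\|_{L^\infty_tL^1_x}.\label{duh}
\end{gather}
If $f$ vanishes on $B(x,r)$ and $r\ge8N|t|$, then for every $k$,
\begin{equation}\label{speed}
|e^{it\Delta}Pf(x)|\lesssim_kN^d(Nr)^{-k}\|f\|_1.
\end{equation}
\end{lemma}

\begin{proof}
The Bernstein and dispersive inequalities give \eqref{disp}, and integrating in time gives \eqref{duh}. The bound \eqref{speed} is non-stationary phase, since the group velocity is at most $4N$.
\end{proof}

\begin{lemma}[Global bound for the source]\label{L:source}
If $|\phi|\le1$ and $|\nabla\phi|\lesssim AN^{1-2/p}$, then $\|P_N(\phi F^A)\|_1\lesssim N^{-2/p}$.
\end{lemma}

\begin{proof}
Let $\Lambda:=\max\{A,N^{2/p}\}$, so that $\|\phi F^\Lambda\|_1\lesssim N^{-2/p}$. The remaining part $\phi(F_\Lambda-F_A)$ is zero unless $\Lambda=N^{2/p}$. In that case, by \eqref{F}, its gradient has $L^1$ norm $\lesssim\Lambda^{p/2-1}+A^{-1}\|\nabla\phi\|_\infty\lesssim N^{1-2/p}$. Bernstein's inequality completes the proof.
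\end{proof}

\section{A localized Morawetz inequality}\label{S:mor}

We begin with two inequalities for a general system of balance laws. Latin indices are spatial, and the matrix $S$ need not be symmetric.

\begin{lemma}\label{L:mor}
Let $\rho\ge0$, $\nabla\rho$, $j$, $S$, $\Pi\ge0$, $G_0$, $G$ be integrable and compactly supported in $I\times\R^d$, where $I$ is an interval. Suppose that
\begin{equation}\label{balance}
\partial_t\rho+\partial_kj_k=G_0,\qquad\partial_tj_k+\partial_lS_{kl}+\partial_k\Pi-\partial_k\Delta\rho=G_k,
\end{equation}
and that for all $\xi\in\R^d$,
\begin{equation}\label{positive}
\xi\cdot S\xi\ge0,\qquad(j\cdot\xi)^2+\tfrac34(\nabla\rho\cdot\xi)^2\le\rho\;\xi\cdot S\xi .
\end{equation}
If $\|G_0\|_{L^1_{t,x}}\le m_0$ and $\|G\|_{L^1_{t,x}}+\|j\|_{L^\infty_tL^1_x}\le m_1$, then
\begin{equation}\label{im}
\bigl\||\nabla|^{\frac{3-d}2}\rho\bigr\|_{L^2_{t,x}}^2\lesssim m_0m_1 .
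\end{equation}
If $d=3$, then also
\begin{equation}\label{ma}
\iint\rho^{1/2}\,\Pi^{3/4}\,dx\,dt\lesssim|I|^{1/4}m_0^{1/2}m_1^{3/4}.
\end{equation}
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, \eqref{positive} is preserved by convolution with a nonnegative mollifier. By Fatou's lemma, we may therefore assume that all the functions are smooth and supported inside a time interval of length $T:=2|I|$. Note that $\|\rho(t)\|_1\le m_0$.

Let $a(x):=|x|$. The time derivative of $\iint\rho(y)\,j(x)\cdot\nabla a(x-y)\,dx\,dy$ equals
\begin{align*}
&\iint\partial_{kl}a(x-y)\bigl[\rho(y)S_{kl}(x)-j_k(x)j_l(y)\bigr]\,dx\,dy\\
&\qquad+\iint\rho(y)\bigl[\Pi(x)\Delta a(x-y)-\rho(x)\Delta^2a(x-y)\bigr]\,dx\,dy,
\end{align*}
plus source terms whose time integral is $O(m_0m_1)$. After symmetrizing in $x$ and $y$, the first line is nonnegative by \eqref{positive} and the convexity of $a$. The pressure term is nonnegative as well. Finally, $-\Delta^2a$ is a positive multiple of the kernel of $|\nabla|^{3-d}$. Integrating in time proves \eqref{im}.

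Now let $d=3$. For large $R$, regard all the functions as defined on the torus $\mathbb T:=(\R/T\Z)\times(\R/R\Z)^3$. Put
\[
\tilde\rho:=\rho+m_0R^{-3},\qquad H_0:=\operatorname{diag}\Bigl(\frac1{Tm_0},\frac1{Rm_1},\frac1{Rm_1},\frac1{Rm_1}\Bigr).
\]
We use the following theorem of Li \cite{Li}; see also \cite{CL}. If $g>0$ is smooth on $\mathbb T$ and has mean $\det H_0$, then there is $\psi\in C^\infty(\mathbb T)$ such that $H:=H_0+\nabla^2_{t,x}\psi$ is positive definite and $\det H=g$. We take $g=\lambda\tilde\rho$. The normalization forces
\[
\lambda\ge(2Tm_0^2m_1^3)^{-1}.
\]
Periodicity and $H>0$ imply $|\partial_t\psi|\le1/m_0$ and $|\partial_k\psi|\le1/m_1$. Testing \eqref{balance} against $\nabla_{t,x}\psi$, we obtain
\begin{equation}\label{test}
\int_{\mathbb T}\mathcal A:H\lesssim1+\frac{\|S\|_{L^1}+\|\Pi\|_{L^1}}{Rm_1},\qquad
\mathcal A:=\begin{pmatrix}\tilde\rho&j^T\\ j&S+\Pi\,\mathrm{Id}-\nabla^2\rho\end{pmatrix}.
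\end{equation}

Let $\ell:=\log\tilde\rho$. Let $\mathcal A_0$ be the matrix obtained from $\mathcal A$ by replacing its lower right block with $j\otimes j/\tilde\rho+\Pi\,\mathrm{Id}$. Then $\mathcal A_0\ge0$ and $\det\mathcal A_0=\tilde\rho\,\Pi^3$. By \eqref{positive} and the arithmetic--geometric mean inequality,
\begin{equation}\label{amgm}
\mathcal A:H\ge\mathcal A_0:H+\mathcal Q\ge4\bigl(\lambda\tilde\rho^2\Pi^3\bigr)^{1/4}+\mathcal Q,
\end{equation}
where $\mathcal Q:=-\tilde\rho H_{kl}(\partial_{kl}\ell+\frac14\partial_k\ell\,\partial_l\ell)$.

We claim that $\int_{\mathbb T}\mathcal Q\ge0$. Write $H^{\mu\nu}$ for the entries of $H^{-1}$, with Greek indices running over spacetime. Differentiating $\log\det H=\ell+\log\lambda$ gives
\[
\partial_k\ell=\tr X_k,\qquad\partial_{kl}\ell=H^{\mu\nu}\partial_{\mu\nu}H_{kl}-\tr(X_kX_l),
\]
where $X_k:=H^{-1/2}(\partial_kH)H^{-1/2}$. Since $(\tr X)^2\le4\tr(X^2)$ for symmetric $4\times4$ matrices, the matrix with entries $\tr(X_kX_l)-\frac14\partial_k\ell\,\partial_l\ell$ is nonnegative. Moreover, $\lambda\tilde\rho H^{-1}$ is the cofactor matrix of a Hessian, and so is divergence free. Therefore
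\[
\int_{\mathbb T}\mathcal Q\ge-\int_{\mathbb T}\tilde\rho H^{\mu\nu}H_{kl}\,\partial_{\mu\nu}H_{kl}=\int_{\mathbb T}\tilde\rho H^{\mu\nu}\,\partial_\mu H_{kl}\,\partial_\nu H_{kl}\ge0.
\]
Combining this with \eqref{test} and \eqref{amgm} and letting $R\to\infty$ proves \eqref{ma}.
\end{proof}

When $d=4$, we will use \eqref{im} through the inequality
\begin{equation}\label{gn}
\int_{\R^4}\rho^{5/3}\,dx\lesssim\bigl\||\nabla|^{-1/2}\rho\bigr\|_2^{4/3}\|\nabla\sqrt\rho\|_2^{2/3}.
\end{equation}
This follows by combining the interpolation inequality $\|\rho\|_{5/3}\lesssim\||\nabla|^{-1/2}\rho\|_2^{2/3}\|\nabla\rho\|_{5/4}^{1/3}$ with the H\"older bound $\|\nabla\rho\|_{5/4}\le2\|\rho\|_{5/3}^{1/2}\|\nabla\sqrt\rho\|_2$.

We now apply Lemma~\ref{L:mor} to the difference between $u$ and a bounded function. Define
\[
\Gamma(L,\tau):=\begin{cases}L^{-\vartheta}(L\tau)^{\frac{1-\vartheta}4}\ \text{ with }\vartheta:=\frac{6-p}{3(p-2)},&d=3,\\[2pt] \tau^{\frac{3-p}2},&d=4.\end{cases}
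\]

\begin{proposition}[Localized Morawetz inequality]\label{P:mor}
Let $L^{-1}\le\delta\le1$, $\tau\le\delta/L$, and $A\ge1$. Let $J$ be an interval of length at most $\tau$, and $\tilde J$ its $\tau$-neighborhood. Let $B\subset\tilde B$ be concentric balls whose radii differ by $\gtrsim\delta$. Suppose that $u=v+w$ with $w\in C_tH^2_x\cap C^1_tL^2_x$, and that on $\tilde J\times\tilde B$,
\begin{gather*}
iw_t+\Delta w=F^A+f,\qquad|v|\le A/20,\qquad|\nabla v|\lesssim LA,\qquad A\|F^A\|_{L^1_{t,x}}\lesssim L^{-2},\\
L\|w\|_{L^\infty_tL^2_x}+\|\nabla w\|_{L^\infty_tL^2_x}+L\|f\|_{L^1_tL^2_x}+\|\nabla f\|_{L^1_tL^2_x}\lesssim1 .
\end{gather*}
Then $\displaystyle\int_J\int_B|F^A|\,dx\,dt\lesssim L^{-2}\,\Gamma(L,\tau)$.
\end{proposition}

\begin{proof}
Put $\rho:=|w|^2$, $j:=2\Im(\bar w\nabla w)$, and $K_{kl}:=4\Re(\partial_k\bar w\,\partial_lw)$. With the notation $\{g,h\}:=\Re(\bar g\nabla h-\bar h\nabla g)$, we have
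\[
\partial_t\rho+\partial_kj_k=2\Im(\bar wf-\bar vF^A),\qquad\partial_tj_k+\partial_lK_{kl}-\partial_k\Delta\rho=2\{F^A+f,w\}_k .
\]
Write $F^A=Uu$, where $U:=(V(|u|)-V(A))_+$. Then $2\{F^A,u\}=-2|u|^2\nabla U=-\nabla\Pi_0$, where $\Pi_0:=2\int_A^{\max\{|u|,A\}}s^2V'(s)\,ds$. Hence
\[
2\{F^A,w\}=-\nabla\Pi-4\Re\bigl(\overline{F^A}\,\nabla v\bigr),\qquad\Pi:=\Pi_0-2\Re(\bar vF^A).
\]
Restricting the integral to $s\ge|u|/2$ and using $V(s/2)\le V(s)/2$ gives $\Pi_0\ge\frac14|u|^2U$. Since $|v|\le|u|/20$ wherever $U\ne0$,
\begin{equation}\label{pressure}
\tfrac18|u|^2U\le\Pi\le3|u|^2U .
\end{equation}

Choose a smooth cutoff $0\le\zeta\le1$, equal to one on $J\times B$ and supported in $\tilde J\times\tilde B$, with $|\partial_t\zeta|\lesssim\tau^{-1}$ and $|\nabla^k\zeta|\lesssim_k\delta^{-k}$. Let $\omega:=\zeta^2$ and
\[
S_{kl}:=\omega K_{kl}+\partial_k\omega\,\partial_l\rho+2\,\partial_l\omega\,\partial_k\rho+12\rho\,\partial_k\zeta\,\partial_l\zeta .
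\]
By the product rule,
\[
\omega\,\partial_k\Delta\rho=\partial_k\Delta(\omega\rho)-\partial_l\bigl(\partial_k\omega\,\partial_l\rho+2\,\partial_l\omega\,\partial_k\rho\bigr)+O\bigl(\delta^{-2}|\nabla\rho|+\delta^{-3}\rho\bigr).
\]
Thus $(\omega\rho,\omega j,S,\omega\Pi)$ solves \eqref{balance}, with sources supported in $\tilde J\times\tilde B$ and obeying
\begin{align*}
|G_0|&\lesssim\tau^{-1}|w|^2+\delta^{-1}|w||\nabla w|+A|F^A|+|w||f|,\\
|G|&\lesssim\tau^{-1}|w||\nabla w|+\delta^{-1}\bigl(|\nabla w|^2+\Pi\bigr)+\delta^{-3}|w|^2\\
&\qquad+LA|F^A|+|f||\nabla w|+|w||\nabla f|.
\end{align*}
By the hypotheses, \eqref{pressure}, and \eqref{energy}, we may take $m_0\sim L^{-2}$ and $m_1\sim L^{-1}$.

To check \eqref{positive} at a point, multiply $w$ by a constant phase so that $w\ge0$ there. Write $\zeta\,\xi\cdot\nabla w=a+ib$ and $w\,\xi\cdot\nabla\zeta=c$, with $a,b,c$ real. Then
\begin{gather*}
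\omega j\cdot\xi=2\sqrt{\omega\rho}\;b,\qquad\nabla(\omega\rho)\cdot\xi=2\sqrt{\omega\rho}\,(a+c),\\
\xi\cdot S\xi=4a^2+4b^2+12ac+12c^2=4b^2+3(a+c)^2+(a+3c)^2 .
\end{gather*}
So Lemma~\ref{L:mor} applies.

Suppose $d=3$. Using $U\le|u|^p$, the bound \eqref{pressure}, and $|w|\sim|u|$ where $U\neq0$, we get
\[
|F^A|=\bigl(|u|U^{\frac3p}\bigr)^\vartheta\bigl(|u|U^{\frac{3(p+2)}{4p}}\bigr)^{1-\vartheta}\lesssim(\rho^2)^\vartheta\bigl(\rho^{1/2}\Pi^{3/4}\bigr)^{1-\vartheta}.
\]
By H\"older, \eqref{im}, and \eqref{ma}, the integral of this over $J\times B$ is
\[
\lesssim L^{-3\vartheta}\bigl(\tau^{1/4}L^{-7/4}\bigr)^{1-\vartheta}=L^{-2}\Gamma(L,\tau).
\]

Suppose $d=4$. Then \eqref{im} and \eqref{gn} give $\iint(\omega\rho)^{5/3}\lesssim L^{-2}\tau^{1/3}$, while $\iint\omega\rho\lesssim L^{-2}\tau$. As $|F^A|\lesssim\rho^{(p+1)/2}$ and $1<\frac{p+1}2<\frac53$, H\"older's inequality yields the bound $L^{-2}\tau^{(3-p)/2}$.
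\end{proof}

\section{Induction on frequency}\label{S:ind}

Fix $0<\kappa<\kappa_*:=1/(1+D)$, and then a sufficiently small $\eps\in(0,\kappa)$. Let $L_0\ge1$ be dyadic. For dyadic $L\ge1$ we define a length and an amplitude by
\[
\delta_L:=\begin{cases}L^{-\kappa},&L\le L_0,\\L_0^{-\kappa}(L/L_0)^{-\eps},&L\ge L_0,\end{cases}
\qquad
A_L:=\begin{cases}L^{\beta+\eps}\delta_L^{-1/2},&d=3,\\L^{\frac13+\eps}\delta_L^{-2/3},&d=4.\end{cases}
\]
We also define two time scales and a threshold:
\[
\sigma_L:=L^{-1}(LA_L)^{-\frac2d},\qquad\tau_L:=L^{\frac d2-1}A_L^{-1}\sigma_L,\qquad Z_L:=L^{-2-\eps}A_L^{-1}.
\]
Each of these changes by a bounded factor when $L$ doubles. Moreover, $L^{-\eps}A_L$ is increasing, $\tau_L$ is decreasing, $L\delta_L\ge L^{1-\kappa}$, and $\delta_L-\delta_{2L}\sim\delta_L$. The time scales are chosen so that
\begin{equation}\label{ident}
\frac{Z_L}{\tau_L}\,\sigma_L^{1-\frac d2}=L^{-\eps}A_L,\qquad\frac{Z_L}{\tau_L}\,\sigma_L\,L^{\frac d2}=L^{-1-\eps}.
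\end{equation}

\begin{lemma}[Choice of exponents]\label{L:exp}
For $\eps$ small enough, independently of $L_0$, and all dyadic $L\ge1$,
\begin{gather}
L^\beta\delta_L^{1-\frac d2}\le L^{-\eps}A_L,\label{p1}\\
L^{-2}\le\sigma_L\le\tau_L\le L^{-1-\eps}\delta_L,\label{p2}\\
A_L^p\,\tau_L\le L^{-3\eps},\qquad A_L\,\Gamma(L,\tau_L)\le L^{-2\eps}.\label{p3}
\end{gather}
\end{lemma}

\begin{proof}
Write $A_L=L^\theta$, and put
\[
\theta_*:=\beta+\frac{\kappa_*}2=\frac{33-5p}{8p-6}\quad(d=3),\qquad\theta_*:=\frac{1+2\kappa_*}3=\frac{3-p}{3p-5}\quad(d=4).
\]
For small $\eps$ we have $\theta\le\theta_*-\frac14(\kappa_*-\kappa)$. Also $\theta_*<\frac d2-1$, which gives the first two inequalities in \eqref{p2}.

If $d=3$, then \eqref{p1} is an equality, and $L\tau_L=L^{-1/6}A_L^{-5/3}\le A_L^{-2}\le L^{-\eps}\delta_L$. The two quantities in \eqref{p3} are $L$ raised to the powers
\[
\bigl(p-\tfrac53\bigr)(\theta-\theta_*)-\frac{(p-4)(5p-12)}{8p-6}\qquad\text{and}\qquad\frac{4p-3}{9(p-2)}(\theta-\theta_*).
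\]
If $d=4$, then \eqref{p1} follows from $1-\kappa_*=\frac{6(p-2)}{3p-5}\ge3\beta$, and $L\tau_L=L^{-3\eps/2}\delta_L$. The two powers are now
\[
\bigl(p-\tfrac32\bigr)(\theta-\theta_*)-\frac{(p-1)(p-2)}{3p-5}\qquad\text{and}\qquad\frac{3p-5}4(\theta-\theta_*).
\]
All four powers are bounded above by a negative number independent of $\eps$.
\end{proof}

From \eqref{p1} and $\delta_L\ge L^{-1}$ we also obtain
\begin{equation}\label{p4}
\delta_L^{-1}\le A_L^{\frac2{d-2}}\le A_L^{p/2},\qquad\text{and hence}\qquad\delta_L^{-1}\le A_LL^{1-\frac2p}.
\end{equation}

Given a point $(t_0,x_0)$, define the nested intervals and balls
\[
I_L:=\Bigl\{|t-t_0|\le\frac{\delta_{L_0}}{L_0}+\frac{\delta_L}L\Bigr\},\qquad B_L:=\{|x-x_0|\le\delta_{L_0}+\delta_L\}.
\]
We say that $\mathbf H(L)$ holds if
\begin{gather}
\sup_{t\in I_L}\bigl\|(|u(t)|-\tfrac12A_L)_+\bigr\|_{L^2(B_L)}\le L^{\eps-1},\label{Ha}\\
\int_J\int_{B_L}|F^{A_L}|\,dx\,dt\le Z_L\quad\text{for all intervals $J\subset I_L$ with $|J|\le\tau_L$.}\label{Hb}
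\end{gather}

\begin{proposition}[Propagation to all frequencies]\label{P:ind}
For every dyadic $L_1\geq 1$ there is $L_*>L_1$, independent of $n$ and $(t_0,x_0)$, with the following property. If $L_0\ge L_*$, $t_0>2/L_1$, and $\mathbf H(L)$ holds for $L_1\le L\le L_0$, then $\mathbf H(L)$ holds for all $L\ge L_1$.
\end{proposition}

The rest of this section is the proof. Let $L\ge L_0$, and assume $\mathbf H(M)$ for $L_1\le M\le L$. We will deduce $\mathbf H(2L)$, and we may take $L$ large depending on $L_1$. We omit the subscript $L$ from $A,\delta,\sigma,\tau,Z$.

For a small constant $c>0$, choose smooth cutoffs $0\le\phi_M\le1$ supported in $B_M$, equal to one on the $c\delta_M$-neighborhood of $B_{2M}$, with $|\nabla\phi_M|\lesssim\delta_M^{-1}$. Put $\chi_M(t,x):=1_{I_M}(t)\phi_M(x)$. Let $\tilde B\subset B^*$ be the neighborhoods of $B_{2L}$ of widths $c\delta/4$ and $c\delta/2$. Let $I^*$ be the $3\tau$-neighborhood of $I_{2L}$. By \eqref{p2}, $I^*$ lies in $I_L\subset(0,\infty)$, at distance $\gtrsim\delta/L$ from the complement of $I_L$.

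\begin{lemma}[The incoming wave is bounded]\label{L:incoming}
On $I^*\times B^*$,
\[
\bigl|P_{\le L}\bigl[e^{it\Delta}u_0+\Du(F-\chi_LF^A)\bigr]\bigr|\le A/40 .
\]
\end{lemma}

\begin{proof}
The linear term is $O(1)$, since $u_0\in H^3$. For the other term, we telescope:
\[
F-\chi_LF^A=F_{A_{L_1}}+(1-\chi_{L_1})F^{A_{L_1}}+\sum_{L_1\le M<L}(g_M+h_M),
\]
where
\[
g_M:=(\chi_M-\chi_{2M})F^{A_M},\qquad h_M:=\chi_{2M}\bigl(F_{A_{2M}}-F_{A_M}\bigr).
\]
For the terms with index $M$, we write $P_{\le L}=P_{\le M}+\sum_{M<N\le L}P_N$. Let $P$ denote one of these summands, with the convention that $N=M$ for the first. Fix $(t,x)\in I^*\times B^*$.

\emph{The terms $g_M$.} There is a constant $c'>0$ such that $g_M(s,y)=0$ whenever $|s-t|\le c'\delta_M/M$ and $|y-x|\le8c'\delta_M$. Since $N\delta_M\ge N^{1-\kappa}$, the bounds \eqref{speed} and \eqref{F} show that the times $|s-t|\le c'\delta_M/N$ contribute $O(1)$ to $P\Du g_M(t,x)$. For the other times we use the dispersive estimate.

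If $N>M$, then Lemma~\ref{L:source} applies by \eqref{p4}. Together with \eqref{p1}, it gives the bound
\[
N^{-\frac2p}(\delta_M/N)^{1-\frac d2}=N^\beta\delta_M^{1-\frac d2}\le L^{-\eps}A .
\]
If $N=M$, we cut the time axis into intervals of length $\tau_M\le\delta_M/M$ and use \eqref{Hb} on each. By \eqref{p2} and \eqref{ident}, this gives the bound
\[
Z_M\tau_M^{-\frac d2}\le\frac{Z_M}{\tau_M}\sigma_M^{1-\frac d2}=M^{-\eps}A_M\le L^{-\eps}A .
\]

\emph{The terms $h_M$.} At each time in $I_{2M}$, the function $h_M$ vanishes outside $E:=B_M\cap\{|u|>A_M\}$. By \eqref{Ha},
\[
A_M|E|^{1/2}\le\|u\|_{L^2(E)}\le2M^{\eps-1}.
\]
We have $M|h_M|+|\nabla h_M|\lesssim A_M^p(M|u|+|\nabla u|)1_E$. Therefore
\[
\|Ph_M\|_2\lesssim N^{-1}M^\eps A_M^p,\qquad\|Ph_M\|_1\lesssim N^{-1}M^\eps A_M^p\cdot M^{\eps-1}A_M^{-1}.
\]
Using \eqref{duh}, the fact that $d\le4$, and \eqref{p3}, we get
\[
|P\Du h_M|\lesssim M^{\frac d2-2+2\eps}A_M^p(MA_M)^{-\frac2d}=M^{2\eps}A_M^{p+1}\tau_M\le M^{-\eps}A_M\le L^{-\eps}A .
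\]

\emph{The first two terms.} By \eqref{duh} and \eqref{F}, the term $F_{A_{L_1}}$ contributes $O_{L_1}(\log L)$. For $(1-\chi_{L_1})F^{A_{L_1}}$, the frequencies up to $L_1$ contribute $O_{L_1}(1)$ by \eqref{duh}. The higher frequencies are estimated as for $g_{L_1}$.

The total is $O_{L_1}(\log L)+O(L^{-\eps}A\log^2L)$. Since $A\ge L^\beta$, this is at most $A/40$ for large $L$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:ind}]
Let $J=[a,a']\subset I_{2L}$ have length at most $\tau$. We will verify the hypotheses of Proposition~\ref{P:mor} with $B=B_{2L}$.

\emph{Step 1: The decomposition.} Let $b(s):=\|\chi_LF^A(s)\|_1$. By \eqref{Hb}, the integral of $b$ over any interval of length $\tau$ is at most $Z$. Averaging in $t_1$, we find $t_1\in[a-2\tau,a-\tau]$ such that
\begin{equation}\label{good}
\int_0^\infty(\sigma+s)^{-\frac d2}\,b(t_1-s)\,ds\lesssim\frac Z\tau\,\sigma^{1-\frac d2}=L^{-\eps}A .
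\end{equation}
On $J^*:=[t_1,a'+\tau]\subset I^*$, define
\[
y:=P_{\le L}\Du\bigl(1_{\{s>t_1-\sigma\}}\chi_LF^A\bigr),\qquad w:=P_{>L}u+y,\qquad v:=P_{\le L}u-y .
\]
Bernstein's inequality, \eqref{good}, and \eqref{ident} give
\begin{equation}\label{y}
\|y(t_1)\|_2\lesssim L^{\frac d2}\frac Z\tau\,\sigma\le L^{-1},\qquad\sup_{J^*}\|y\|_2\lesssim L^{\frac d2}Z\le1 .
\end{equation}
In particular, $\|v\|_\infty\lesssim L^2$.

By Duhamel's formula, $v$ is the sum of the function in Lemma~\ref{L:incoming} and $P_{\le L}\Du(1_{\{s\le t_1-\sigma\}}\chi_LF^A)$. For $t\ge t_1$, the latter is $O(L^{-\eps}A)$ by \eqref{disp} and \eqref{good}. Since $\nabla v=\nabla P_{\le2L}v$ and $L\delta\ge L^{1-\kappa}$, we conclude that
\begin{equation}\label{v}
|v|\le A/20\ \text{ on }J^*\times B^*,\qquad|\nabla v|\lesssim LA\ \text{ on }J^*\times\tilde B .
\end{equation}

On $J^*\times\R^d$ we have $iw_t+\Delta w=F^A+f$, where
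\[
f:=P_{>L}F_A-P_{\le L}\bigl((1-\phi_L)F^A\bigr).
\]
The second term is $O(L^2)$ in $L^2(\R^d)$. By the decay of the kernel of $P_{\le L}$, it is $O(L^{-10})$ in $H^1(B^*)$. So by \eqref{F} and \eqref{p3},
\begin{equation}\label{f}
L\|f\|_{L^2(B^*)}+\|\nabla f\|_{L^2(B^*)}\lesssim A^p\le\tau^{-1}.
\end{equation}

\emph{Step 2: The mass of $w$.} Let
\[
\varpi(x):=\Bigl(1+\frac{\dist(x,\tilde B)}{L\tau}\Bigr)^{-10/\eps},\qquad X(t):=\|\varpi w(t)\|_2^2 .
\]
Then $|\nabla\varpi|\lesssim\varpi/(L\tau)$. By \eqref{p2}, we have $\varpi\lesssim L^{-10}$ outside $B^*$, and $\varpi(x)\le(1+L|x-x'|)^{10/\eps}\varpi(x')$. The last inequality and $y=P_{\le2L}y$ imply $\|\varpi\nabla y\|_2\lesssim L\|\varpi y\|_2$. Since $L\|P_{>L}u\|_2+\|\nabla P_{>L}u\|_2\lesssim1$, it follows that
\[
\|\varpi\nabla w\|_2\lesssim1+LX^{1/2}.
\]
Recall that $\Im(\bar wF^A)=-\Im(\bar vF^A)$. The local mass identity, \eqref{v}, and \eqref{f} now yield
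\begin{align*}
X'&\lesssim\frac{X^{1/2}(1+LX^{1/2})}{L\tau}+\int\varpi^2|v||F^A|\,dx+X^{1/2}\|\varpi f\|_2\\
&\lesssim\tau^{-1}(X+L^{-2})+A\,b(t).
\end{align*}
We have $X(t_1)\lesssim L^{-2}$ by \eqref{y}. Also $|J^*|\le4\tau$, so that $A\int_{J^*}b\le4AZ\lesssim L^{-2}$. Gronwall's inequality gives $X\lesssim L^{-2}$, and hence
\begin{equation}\label{w}
L\|w(t)\|_{L^2(\tilde B)}+\|\nabla w(t)\|_{L^2(\tilde B)}\lesssim1\qquad\text{for }t\in J^*.
\end{equation}

\emph{Step 3: Closing the induction.} On $J\times B_{2L}$ we have $(|u|-\frac12A_{2L})_+\le|w|$ by \eqref{v}. As $J$ was arbitrary, \eqref{w} proves \eqref{Ha} at frequency $2L$ when $L$ is large.

By \eqref{Hb}, \eqref{v}, \eqref{f}, and \eqref{w}, Proposition~\ref{P:mor} applies. With \eqref{p3}, it gives
\[
\int_J\int_{B_{2L}}|F^{A_{2L}}|\le\int_J\int_{B_{2L}}|F^A|\lesssim L^{-2}\Gamma(L,\tau)\le L^{-\eps}Z .
\]
For large $L$, the left-hand side is therefore at most $Z_{2L}$. Since $\tau_{2L}\le\tau$, this proves \eqref{Hb} at frequency $2L$.
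\end{proof}

\section{The singular set}\label{S:end}

We now restore the index $n$, and let $u$ be a weak solution. The classical solution is bounded on some interval $[-T_0,T_0]$. By this and time reversal, it suffices to consider points with $t_0\ge T_0$. We always take $L_1>2/T_0$.

\begin{lemma}\label{L:limit}
Let $\eps$ be small enough, depending also on $q$, and let $L_0\ge L_*$. Suppose that $u^n$ satisfies $\mathbf H(L)$ for $L_1\le L\le L_0$, for all large $n$ in the subsequence defining $u$. Then $u\in L^\infty_tL^q_x$ on the cylinder
\[
\{|t-t_0|\le L_0^{-1-\kappa},\ |x-x_0|\le L_0^{-\kappa}\},
\]
with a bound independent of $(t_0,x_0)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{P:ind}, $u^n$ satisfies \eqref{Ha} for all $L\ge L_1$. Hence so does $u$. At each time, the part of the cylinder where $|u|>A_L$ thus has measure at most $4L^{2\eps-2}A_L^{-2}$. It remains to check that $\sum_LA_L^{q-2}L^{2\eps-2}<\infty$. For $L\ge L_0$ we have $A_L\lesssim_{L_0}L^{\theta_0+2\eps}$, where $\theta_0=\beta$ if $d=3$ and $\theta_0=\frac13$ if $d=4$. Since $q<q_*=2+2/\theta_0$, the sum converges for small $\eps$.
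\end{proof}

\begin{lemma}[Starting the induction]\label{L:base}
Let $L\le L_0$ exceed a constant independent of $L_0$, and let $n\ge A_L$. If
\[
\int_{|t-t_0|\le3L^{-1-\kappa}}\int_{|x-x_0|\le3L^{-\kappa}}e_n\,dx\,dt\le L^{-2-\eps},
\]
then $u^n$ satisfies $\mathbf H(L)$.
\end{lemma}

\begin{proof}
Write $A=A_L$ and $\delta=L^{-\kappa}$. The bound \eqref{Hb} follows from $|F^A|\le e_n/A$.

For \eqref{Ha}, let $0\le\zeta\le1$ be a cutoff equal to one on $B(x_0,2\delta)\supset B_L$ and supported in $B(x_0,3\delta)$, with $|\nabla\zeta|\lesssim\delta^{-1}$. By \eqref{p4},
\begin{equation}\label{cut}
|\nabla\zeta|^2|u^n|^2\lesssim A^p|u^n|^2\lesssim e_n\qquad\text{where }|u^n|>A/8 .
\end{equation}
Choose a smooth function $\Phi$ with $0\le\Phi(s)\le s$ and $|\Phi'|+s|\Phi''|\lesssim1$, which vanishes for $s\le A^2/16$ and equals $s$ for $s\ge A^2/4$. Put $Y(t):=\int\zeta^6\Phi(|u^n|^2)\,dx$. Local conservation of mass and \eqref{cut} give
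\[
|Y'(t)|=2\Bigl|\int\Im(\overline{u^n}\nabla u^n)\cdot\nabla\bigl(\zeta^6\Phi'(|u^n|^2)\bigr)\,dx\Bigr|\lesssim\int_{B(x_0,3\delta)}e_n\,dx .
\]
So $Y$ varies by $O(L^{-2})$ on the given time interval. At some time $t_*$ in that interval, the last integral is at most $(L\delta)^{-1}\le1$. By Sobolev embedding, \eqref{cut}, and \eqref{p4},
\[
Y(t_*)\lesssim A^{-\frac4{d-2}}\bigl\|\zeta(|u^n(t_*)|-\tfrac18A)_+\bigr\|_{\frac{2d}{d-2}}^{\frac{2d}{d-2}}\lesssim\delta^2(L\delta)^{-\frac d{d-2}}\le L^{-2}.
\]
Thus $Y\lesssim L^{-2}$ throughout, which implies \eqref{Ha} for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:local}]
Take $\kappa:=1/(1+\alpha)<\kappa_*$, and take $\eps<\kappa(\gamma-\alpha)$ small. With $r=3L^{-\kappa}$, the closed cylinder in Lemma~\ref{L:base} is contained in the one in the theorem. Its $\mu$-measure is therefore $O(L^{-2-\kappa(\gamma-\alpha)})$. Choose $L_1$ large enough for Lemma~\ref{L:base}, and so that this measure is less than $L^{-2-\eps}$ for all $L\ge L_1$. Then fix $L_0\ge L_*$.

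Only finitely many dyadic $L$ lie in $[L_1,L_0]$. Since $e_n\,dx\,dt\rightharpoonup\mu$, Lemma~\ref{L:base} applies to all of them once $n$ is large. Lemma~\ref{L:limit} shows that $(t_0,x_0)$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Fix $t$ and $\gamma>\alpha>D$. For dyadic $r\le1$, let $X_r$ be the set of $x$ for which the cylinder of Theorem~\ref{T:local} centered at $(t,x)$ has $\mu$-measure greater than $r^{2+\alpha+\gamma}$. By \eqref{energy}, the time slab containing these cylinders has measure $O(r^{2+\alpha})$. Hence a maximal $3r$-separated subset of $X_r$ has $O(r^{-\gamma})$ points, and $X_r$ is covered by that many balls of radius $3r$.

By Theorem~\ref{T:local}, each point of $\Sigma_t$ lies in infinitely many $X_r$. Thus $\dim_{\mathcal H}\Sigma_t\le\gamma$, and we may let $\gamma\downarrow D$. The set $\Sigma$ is closed by definition. As $D<d$, it has measure zero by Fubini's theorem.

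It remains to show that $\Sigma$ is bounded. The nonlinearity in \eqref{approx} has nonnegative pressure, so the usual interaction Morawetz inequality \cite{CKSTT0,RV} applies. That is, the computation proving \eqref{im}, with no sources and with boundary terms controlled by \eqref{energy}, bounds $|\nabla|^{(3-d)/2}|u^n|^2$ in $L^2(\R\times\R^d)$ uniformly in $n$. With \eqref{gn}, this gives $u\in L^4(\R\times\R^3)$ or $u\in L^{10/3}(\R\times\R^4)$, respectively.

For a fixed bump function $\zeta$, the quantity $\int\zeta(x-x_0)|u(t,x)|^2\,dx$ is Lipschitz in $t$, uniformly in $x_0$. It follows that
\begin{equation}\label{decay}
\sup_{|t-t_0|\le2}\|u(t)\|_{L^2(B(x_0,2))}\to0\qquad\text{as }|t_0|+|x_0|\to\infty .
\end{equation}
Now fix admissible $\kappa$, $\eps$, $L_1$, and $L_0\ge L_*$. For all $A,\Lambda\ge1$,
\[
\|F^A\|_{L^1(B(x_0,2))}\lesssim\Lambda^{-1}+\Lambda^p\|u^n\|_{L^2(B(x_0,2))}.
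\]
Choose first $\Lambda$, then $|t_0|+|x_0|$, and then $n$ large. By \eqref{decay} and the convergence $u^n\to u$, the finitely many conditions $\mathbf H(L)$ with $L_1\le L\le L_0$ all hold. By Lemma~\ref{L:limit}, every point far enough from the origin is regular.
\end{proof}

\begin{remark}\label{R:blowup}
If the classical solution has finite lifespan $T$, then $\Sigma_T\ne\emptyset$. Indeed, suppose otherwise. By compactness and the uniform bound at infinity just obtained, $\|u(t)\|_{L^q(Q)}$ is bounded uniformly over unit cubes $Q$ and times near $T$. Let $r:=2+2q/d$. By H\"older and Sobolev,
\[
\int_Q|u|^r\,dx\lesssim\|u\|_{H^1(Q)}^2\|u\|_{L^q(Q)}^{2q/d}.
\]
Summing over $Q$ shows that $u$ is bounded in $L^r(\R^d)$ near $T$. Since $r>dp/2$, this is a subcritical bound, and the standard Strichartz argument continues the classical solution beyond $T$.
\end{remark}

\end{document}
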